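\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\frakW}{\mathfrak{W}}
\newcommand{\frakX}{\mathfrak{X}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Vol}{\operatorname{Vol}}
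\newcommand{\diag}{\operatorname{diag}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defi}[equation]{Definition}
\numberwithin{equation}{section}

\title[Quantum unique ergodicity of Eisenstein series]{Quantum unique ergodicity of Eisenstein series for $\SL_n$ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantum unique ergodicity for all unitary Eisenstein series on congruence quotients of the symmetric space of $\SL_n$ over any number field. The parabolic subgroup, the inducing cuspidal or residual forms, and the spectral parameter may all vary, provided that the Laplace eigenvalue tends to infinity. This extends the equidistribution theorems of Luo--Sarnak, Koyama, Truelsen and Kim--Lee for $n=2$, and settles the non-degenerate case left open by Zhang for $n\geq 3$. The proof uses Hecke operators and ergodic theory in place of subconvexity.
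\end{abstract}

\maketitle

\section{Introduction}
Let $S$ be a symmetric space of noncompact type, and let $X=\Gamma\backslash S$ be a congruence quotient. To a Laplace eigenfunction $\phi$ on $X$ one attaches the measure $d\mu_\phi=|\phi|^2dV$. The arithmetic form of the \emph{quantum unique ergodicity} conjecture \cite{RS,SV1} predicts that $\mu_\phi$ becomes proportional to the volume as $\phi$ runs through Hecke--Maass forms of growing eigenvalue. For surfaces this is a theorem of Lindenstrauss \cite{Lin}, completed in the noncompact case by Soundararajan \cite{Sound}; see \cite{Eff1,Eff2} for recent effective versions. Silberman and Venkatesh \cite{SV2} treated non-degenerate sequences on the compact quotients that come from division algebras of prime degree, and Shem-Tov and Silberman \cite{SS} treated products of hyperbolic $2$- and $3$-spaces.

When $X$ is noncompact, the same question arises for the Eisenstein series that span the continuous spectrum. Their mass is infinite, so one compares the masses of two compact sets. Luo and Sarnak \cite{LS} showed on the modular surface that this ratio tends to the ratio of the volumes. Koyama \cite{Koy} obtained the analogous result for imaginary quadratic fields of class number one, and Truelsen \cite{Tru} for totally real fields of narrow class number one. Kim and Lee \cite{KL} recently covered all imaginary quadratic fields.

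Much less is known for $\SL_n$ with $n\geq3$. Zhang \cite{Zha} proved equidistribution for the series on $\SL_n(\Z)$ induced from the constant function on the parabolic subgroup of type $(n-1,1)$; see also \cite{CDK}. The Fourier expansion of this series has only degenerate terms. Zhang points out that the non-degenerate series are much harder, since they lead to shifted convolution problems of higher degree.

In this paper we treat all unitary Eisenstein series, for every $n$, every number field and every level. They may be induced from cusp forms or residual forms on any Levi subgroup, including the whole group. An \emph{Eisenstein sum of length $D$} is a sum of at most $D$ such series with a common infinitesimal character.

\begin{thm}\label{thm:que}
Let $F$ be a number field, let $n\geq2$, let $\Gamma\subset\SL_n(\calO_F)$ be a congruence subgroup, and let $X=\Gamma\backslash S$, where $S$ is the symmetric space of $\SL_n(F\otimes\R)$. Let $(\phi_j)$ be a sequence of nonzero unitary Eisenstein series on $X$, or of nonzero Eisenstein sums of a fixed length $D$, whose Laplace eigenvalues tend to infinity. Then
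\[\lim_{j\to\infty}\frac{\mu_{\phi_j}(A)}{\mu_{\phi_j}(B)}=\frac{\Vol(A)}{\Vol(B)}\]
for all compact Jordan measurable sets $A,B\subset X$ with $\Vol(B)>0$.
\end{thm}

Definition~\ref{def:eis} makes the terms precise. The inducing forms may vary with $j$, and the spectral parameter may approach, or lie on, the walls of the Weyl chamber. The series attached to a cusp of a Bianchi group is an Eisenstein sum whose length is the class number, so Theorem~\ref{thm:que} contains \cite[Theorem~1]{KL}. Unlike the earlier proofs for Eisenstein series, ours gives neither a rate of convergence nor an asymptotic formula for $\mu_{\phi_j}(A)$ itself.

Those proofs unfold the integral of $|\phi_j|^2$ against a test form, recognize a product of $L$-functions, and apply subconvexity. No such identity is available for general Eisenstein series on $\SL_n$. The ergodic method of Lindenstrauss needs no identity, but it does need a finite limit measure. An Eisenstein series can only be normalized on a compact set, and a priori its mass on a larger compact set is then unbounded along the sequence. Moreover, its constant terms have infinite mass and concentrate on subvarieties of phase space.

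The main new ingredient is the following estimate, which is uniform in the inducing data and in the spectral parameter. Let $X_R$ be the ball of radius $R$ about a fixed point of $X$.

\begin{thm}\label{thm:cusp}
There are constants $R_0,C,\eta>0$, depending only on $X$ and $D$, such that every Eisenstein sum $\phi$ of length $D$ satisfies
\[\mu_\phi(X_R)\leq CR^C\mu_\phi(X_{R_0})\qquad(R\geq1).\]
If $\phi$ is square-integrable, then $\mu_\phi(X\setminus X_R)\leq Ce^{-\eta R}\mu_\phi(X)$.
\end{thm}

Proposition~\ref{prop:cusp} is more precise: it gives exponential decay for every $\phi$ once the unitary part of a constant term is removed. Estimates in the cusp were obtained in \cite{Sound,dFS} from relations among Fourier coefficients. We show instead that Hecke operators at many primes force the height in a cusp to have large variance. This gives a differential inequality for the Laplace transform of the mass, whose solutions blow up unless the mass stays in a fixed compact set. No bound towards the Ramanujan conjecture is used.

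Given this estimate, we show that the constant terms vanish in the limit, so that the limit measure is finite. To identify it, we combine the amplification method of Bourgain and Lindenstrauss \cite{BL} and of \cite{SV2} with an idea of Einsiedler and Lindenstrauss \cite{EL}: entropy that remains positive after conditioning on the leafwise measures produces unipotent invariance. As in \cite{SS}, concentration on proper subgroups has to be excluded separately.

Section~\ref{sec:arith} sets up the notation and the properties of constant terms. Section~\ref{sec:hecke} proves two non-concentration results for Hecke eigenvectors. We prove Theorem~\ref{thm:cusp} in Section~\ref{sec:cusp} and Theorem~\ref{thm:que} in Section~\ref{sec:que}.

\section{Arithmetic locally symmetric spaces}\label{sec:arith}
Let $\A=F_\infty\times\A_f$ be the adele ring of $F$, let $G=\SL_n$, and let $B$ be its upper triangular subgroup. Let $K_\infty$ be the standard maximal compact subgroup of $G_\infty=G(F_\infty)$, so that $S=G_\infty/K_\infty$. For a prime $\frakp$ of norm $q$, let $\calH_\frakp$ be the Hecke algebra of $G_\frakp=G(F_\frakp)$ with respect to $K_\frakp=G(\calO_\frakp)$. After passing to a finite cover, we assume that $\Gamma$ is a torsion-free principal congruence subgroup, with closure $K_f\subset G(\A_f)$. By strong approximation, $X=G(F)\backslash G(\A)/K_\infty K_f$. We call $\frakp$ \emph{good} if it does not divide the level. Unless otherwise stated, $c$, $C$ and all implied constants depend only on $n,F,\Gamma,D$.

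\begin{defi}\label{def:eis}
Let $P$ be a standard parabolic subgroup of $\GL_n$, possibly $\GL_n$ itself. Let $\pi$ be an irreducible unitary automorphic representation of its Levi subgroup that is square-integrable modulo the center. A unitary Eisenstein series on $X$ is the restriction to $G(\A)$ of the series $E(g,f,\lambda)$ of \cite{MW}, where $f$ is a $K_\infty K_f$-fixed vector in the representation induced from $\pi$, and $\lambda$ is purely imaginary.
\end{defi}

These functions are eigenfunctions of $\calH_\frakp$ for good $\frakp$, and of the invariant differential operators on $S$. By unitarity, formally self-adjoint operators have real eigenvalues on them.

For the sake of induction, we allow $G$ to be a product of special linear groups in the rest of this section and in Section~\ref{sec:cusp}. The index $k$ then runs over the simple roots of all factors, and the formulas refer to the factor containing $k$. Let $P_k=M_kN_k$ be the parabolic subgroup of type $(k,n-k)$. For a set $I$ of indices, let $P_I=M_IN_I=\bigcap_{k\in I}P_k$, and let $M_I'$ be the derived group of $M_I$. If $g\in G(\A)$ has Iwasawa diagonal part $\diag(t_1,\dots,t_n)$, put
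\begin{gather*}
h_k(g)=\log|t_1\cdots t_k|_\A,\qquad x_k=2h_k-h_{k-1}-h_{k+1},\\
\ell_k=\frac{h_k}{k(n-k)},\qquad \ell(g)=\max_{k}\max_{\gamma\in G(F)}\ell_k(\gamma g).
\end{gather*}
As in \cite{EMM}, the purpose of the weights $k(n-k)$ is their strict concavity, which gives
\begin{equation}\label{eq:concave}
x_k\geq2\ell-2k(n-k)(\ell-\ell_k).
\end{equation}
Write $x=(x_k)$ and $\|x\|=1+\sum|x_k|$. For large $c_0$, the Siegel set $\frakS=\{g\in B(F)\backslash G(\A):x_k\geq-c_0\text{ for all }k\}$ covers $G(F)\backslash G(\A)$ with bounded multiplicity. On $\frakS$ we have $\ell=\max_k\ell_k+O(1)$ and $1+|\ell|\asymp\|x\|$. For a function $\psi$ on $B(F)\backslash G(\A)$, let $\|\psi\|_x$ be its $L^2$-norm on the box $\{g:0\leq x_k(g)-x_k\leq1\text{ for all }k\}$.

Let $c_k\psi$ be the constant term of $\psi$ along $N_k$. Let $a_k(t)\in G_\infty$ be the positive diagonal matrix, equal at all archimedean places, that is central in $M_k$ and has $x_k(a_k(t))=t$. On left $N_k(\A)$-invariant functions, define
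\[L_k(t)\psi(g)=\delta_B(a_k(t))^{-1/2}\psi(a_k(t)g).\]
Then $\|L_k(t)\psi\|_x=\|\psi\|_{x+te_k}$.

\begin{defi}\label{def:adm}
An automorphic form $\phi$ on $X$ is admissible of order $D$ if
\begin{enumerate}
\item[(a)] $\dim\calH_\frakp\phi\leq D$ for every good $\frakp$;
\item[(b)] for every $k$, the functions $L_k(t)c_k\phi$ span a space of dimension at most $D$, on which each eigenvalue of the generator of $L_k$ has real part either $0$ or at most $-1/2$.
\end{enumerate}
\end{defi}

\begin{lem}\label{lem:adm}
An Eisenstein sum of length $D$ is admissible of order $O(1)$.
\end{lem}
\begin{proof}
Condition (a) is clear. The dimension in (b) is bounded because the generator of $L_k$ is integral over the center of the enveloping algebra. By \cite{MWres}, on each block of the Levi subgroup the real part of the cuspidal exponent of $\pi$ is a string $-\frac{m-1}2,\dots,\frac{m-1}2$, with all entries repeated equally often. For generic $\lambda$, the constant term formula shows that the real parts of the cuspidal exponents of $E(g,f,\lambda)$ are shuffles of these strings. The real parts in (b) are sums of the first $k$ entries of a shuffle, so they lie in $\frac12\Z_{\leq0}$. The polynomial in the generator that annihilates $c_kE$ depends continuously on $\lambda$, and the conclusion extends to all imaginary $\lambda$.
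\end{proof}

Let $\phi$ be admissible. Following Harish-Chandra, we call the part of $c_k\phi$ with purely imaginary eigenvalues the \emph{weak constant term}, and denote it by $w_k\phi$. The eigenvalues of $L_k(1)$ have modulus $1$ or at most $e^{-1/2}$. By B\'ezout's identity, we may therefore take
\begin{equation}\label{eq:weak}
w_k=f_k(L_k(1))\,c_k,
\end{equation}
where the polynomial $f_k$ depends on $\phi$ but has bounded degree and bounded coefficients. These operators commute with each other and with right translations, and
\begin{equation}\label{eq:local}
\|w_k\psi\|_x\ll\sum_{0\leq m<D}\|\psi\|_{x+me_k}.
\end{equation}
We write $w_I=\prod_{k\in I}w_k$.

\begin{lem}\label{lem:levi}
Let $y$ range over a compact subset of $G(\A)$, with $y_\infty$ central in $M_I$. The function $m\mapsto w_I\phi(my)$ is admissible on $M_I'$, of bounded order and level. For $i\notin I$, its weak constant term is $m\mapsto w_iw_I\phi(my)$.
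\end{lem}
\begin{proof}
On $N_I(\A)$-invariant functions, $\calH_\frakp$ acts through the Hecke algebra of $M_I$, which is generated over it as a module by $O(1)$ elements. This gives (a). The one-parameter group attached to $i$ in $M_I'$ is the product of $a_i(t)$ and of elements $a_k(b_kt)$ with $k\in I$ and $b_k\in\R$. The latter have purely imaginary exponents on $w_I\phi$. This gives (b) and the last assertion.
\end{proof}

\section{Non-concentration of Hecke eigenvectors}\label{sec:hecke}
In this section $G=\SL_n$. We need results that apply both to automorphic forms and to their high-frequency limits, so we use the following setting.

A \emph{system} on a standard Borel $G(\A_f)$-space $\frakX$ is a separable unitary representation $\calV$ of $G(\A_f)$ together with an equivariant projection-valued measure on $\frakX$. Thus bounded Borel functions on $\frakX$ act on $\calV$, and each $\Phi\in\calV$ defines a finite measure $\mu_\Phi(E)=\|1_E\Phi\|^2$. Writing $\calV$ as a direct integral over $\frakX$, we can restrict a system to an invariant subset, push it forward along an equivariant map, or pull it back along an equivariant map with fibers of bounded size. If $\frakX$ maps equivariantly to $J\backslash G_\frakp$, then $\calV|_{G_\frakp}$ is induced from $J$, by the imprimitivity theorem \cite{Mac}. We call $\Phi$ \emph{Hecke-finite} if, for almost all $\frakp$, it is $K_\frakp$-fixed and $\dim\calH_\frakp\Phi$ is bounded independently of $\frakp$.

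\subsection{Parabolic subgroups}
The first lemma is a unitary variant of the filtration of Bernstein and Zelevinsky \cite{BZ}. Let $V=F_\frakp^n$. For a subspace $W\subset V$, let $\widetilde P_W$ be its stabilizer in $\GL(V)$, with unipotent radical $N_W=\Hom(V/W,W)$.

\begin{lem}\label{lem:mackey}
Let $0\neq\Lambda\subsetneq V$. Every unitary representation of $\widetilde P_\Lambda$ is a finite orthogonal sum of representations of the following two types:
\begin{enumerate}
\item[(I)] those whose restrictions to $\GL(\Lambda)$ and to $\GL(V/\Lambda)$ are tempered;
\item[(II)] those induced from a representation of $\widetilde P_\Lambda\cap\widetilde P_W$ that is trivial on $N_W$, where $0\neq W\subset\Lambda$ or $\Lambda\subset W\neq V$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $W_{-1}=V$ and $W_0=\Lambda$. A \emph{chain} of length $i\geq0$ is a sequence of nonzero linear maps $\xi_j:W_{j-1}\to W_{j-2}/W_{j-1}$, $1\leq j\leq i$, where $W_j=\ker\xi_j$. Its stabilizer $J\subset\widetilde P_\Lambda$ contains $N_{W_i}$ as an abelian normal subgroup, and maps onto $\GL(W_i)\times\GL(W_{i-1}/W_i)$.

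Consider a representation of $J$ that is trivial on $\Hom(V/W_{i-1},W_i)$. The characters of $N_{W_i}$ that occur in it are given by maps $W_i\to W_{i-1}/W_i$, and $J$ has finitely many orbits on these. By Mackey's theory, the representation is the sum of a part on which $N_{W_i}$ is trivial and of representations induced from stabilizers of chains of length $i+1$. In the latter inducing representations $N_{W_i}$ acts by the character $\xi_{i+1}$, so $\Hom(V/W_i,W_{i+1})$ acts trivially, and we may repeat the step.

Since $\dim W_i$ decreases, the process ends with a finite sum of representations induced from stabilizers of chains, with $N_{W_i}$ acting trivially. If $W_i\neq0$, the summand has type (II). Suppose that $W_i=0$. An element of $\GL(\Lambda)$ that fixes such a chain acts trivially on $V/W_0$, hence on $W_0/W_1$, and so on, and is therefore unipotent. The restriction of the summand to $\GL(\Lambda)$ is then a direct integral of representations induced from unipotent subgroups, so it is tempered. Applying the dual argument to these summands completes the decomposition.
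\end{proof}

Fix $k$ and write $h=h_k$. Let $\tau$ be a unitary representation of $P_k(F_\frakp)$. For $z\in\C$, the spherical vectors in the representation induced from $\tau\otimes e^{-zh}$ form the space $\tau^{P_k\cap K_\frakp}$, which does not depend on $z$. Let $T^z$ denote the action of $T\in\calH_\frakp$ on it.

\begin{lem}\label{lem:twist}
There are constants $d,C_0$ and a set $\calT_\frakp\subset\calH_\frakp$ of $O(1)$ operators, of $L^1$-norm $q^{O(1)}$ and supported on matrices of norm $q^{O(1)}$, with the following property. For $T\in\calT_\frakp$, let $f_T$ be a monic polynomial of degree at most $D$ whose roots have modulus at most $q^D$. Let $z_j=\sigma+ij\theta$, where $-1\leq\sigma\leq1$ and $0<d\theta\log q\leq1$. If $\|f_T(T^{z_j})v_j\|\leq\epsilon$ for all $T\in\calT_\frakp$ and $0\leq j\leq d$, then
\[\|v_0\|\ll(q^{|\sigma|}/\theta)^{C_0}\max_j\|v_j-v_0\|+(q/\theta)^{C_0}\epsilon.\]
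The set $\calT_\frakp$ does not depend on $D$.
\end{lem}
\begin{proof}
Extend $h$ to the corresponding parabolic subgroup $\widetilde P_\Lambda$ of $\GL_n$, trivially on the center, and induce $\tau$ to that group. This enlarges the space of spherical vectors and extends each $T^z$. It then suffices to treat the two types in Lemma~\ref{lem:mackey}. In each case we construct an operator-valued Laurent polynomial $A(z)$ in $q^{-z}$ and a monic polynomial $f$ with the following properties. Both have bounded degree, and the roots of $f$ have size at most $q^{O(1)}$. The coefficients of $A$ have norm $O(1)$, and its leading term has positive degree and an isometry as coefficient. Finally,
\begin{equation}\label{eq:fA}
\|f(A(z_j))v_j\|\ll q^{O(1)}\epsilon.
\end{equation}

In type (I), let $\alpha$ and $\beta$ be the Satake parameters of $\GL_k$ and $\GL_{n-k}$, so that symmetric polynomials in them act on the spherical vectors for the Levi subgroup. They have modulus one. Let $\Pi$ be the projection onto the $\widetilde P_\Lambda(\calO_\frakp)$-fixed vectors. Let $\mathsf T_i$ be the Hecke operator of $\GL_n$ whose Satake transform is the elementary symmetric polynomial $e_i$. The intersection of its support with $\widetilde P_\Lambda$ is a union of double cosets with representatives in the Levi subgroup. Hence
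\[\mathsf T_i^z=\sum_{m}q^{-z(ki/n-m)}\,\Pi\, e_m(\alpha)e_{i-m}(\beta)\,\Pi.\]
For $i=n-k$ and $m=0$ the coefficient is the action of $\diag(1_k,\varpi1_{n-k})$, which preserves the range of $\Pi$ and is an isometry of it. The operator $\mathsf T_n$ is central and unitary. We put $T=\mathsf T_{n-k}^n\mathsf T_n^{k-n}$, which belongs to $\calH_\frakp$, into $\calT_\frakp$, and take $A(z)=T^z$ and $f=f_T$.

In type (II), induction in stages shows that the representation of $\GL_n$ is induced from the Levi subgroup of $\widetilde P_W$. Let $r=\dim W$. The central element $b=\diag(\varpi^{r-n}1_r,\varpi^{r}1_{n-r})$ of that subgroup has determinant one, and $h(b)$ is a positive integer multiple of $\log q$. It acts by $A(z)=e^{-zh(b)}U_0$ with $U_0$ unitary, and it commutes with the Hecke operators. The Satake isomorphism gives a relation $A(z)^e+\sum_{m<e}T_m^zA(z)^m=0$, where the $T_m\in\calH_\frakp$ correspond, up to sign, to the elementary symmetric functions of the Weyl conjugates of $b$. We put the $T_m$ into $\calT_\frakp$, and set
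\[f(Y)=\prod_{(\lambda_m)}\Bigl(Y^e+\sum_{m<e}\lambda_mY^m\Bigr),\]
where each $\lambda_m$ runs over the roots of $f_{T_m}$ with multiplicity. By the Cayley--Hamilton theorem, $f(A(z))$ is a combination of the $f_{T_m}(T_m^z)$ whose coefficients are universal polynomials in $A(z)$, the $T_m^z$ and the roots. This gives \eqref{eq:fA}.

Now discard from $f$ the roots of modulus greater than $1+\max_j\|A(z_j)\|$. This preserves \eqref{eq:fA}. The Laurent polynomial $f(A(z))$ then has coefficients of norm $\ll q^{O(|\sigma|)}$, and its leading coefficient is an isometry. If $d$ is large, Lagrange interpolation at the points $q^{-z_j}$ gives
\[\|v_0\|\ll(q^{|\sigma|}/\theta)^{O(1)}\max_j\|f(A(z_j))v_0\|.\]
The lemma follows on writing $v_0=v_j+(v_0-v_j)$.
\end{proof}

Consider a system on a space that maps equivariantly to $P_k(\A)^1\backslash G(\A)/K_\infty$, where $P_k(\A)^1$ is the kernel of $h$. Then $h$ is a function on the space, and $\calV|_{G_\frakp}$ is induced from $P_k(F_\frakp)$, with $T^z=e^{zh}Te^{-zh}$. For $g\in G_\frakp$, the cocycle $h(\,\cdot\,g)-h(\,\cdot\,)$ is invariant under $G_{\frakp'}$ for every $\frakp'\neq\frakp$. Thus the operators $T^z$ and their adjoints at one prime commute with those at any other prime.

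\begin{prop}\label{prop:spread}
There are $c,C>0$ with the following property. Let $Q$ be large, let $-c\leq\sigma\leq c$, and let $\xi$ be a unit vector in such a system. Suppose that for each good $\frakp$ with $Q\leq q\leq2Q$ the vector $\xi$ is $K_\frakp$-fixed, and that $\|f_T(T^\sigma)\xi\|\leq Q^{-C}$ for $T\in\calT_\frakp$, with $f_T$ as in Lemma~\ref{lem:twist}. Then for every $h_0\in\R$ there is $0<t\ll Q^{-c}$ with $\|e^{it(h-h_0)}\xi-\xi\|\gg1$. In particular, $\|(h-h_0)\xi\|\gg Q^c$.
\end{prop}
\begin{proof}
Assume $C_0\geq1$, and put $c=1/(10C_0)$, $C=3C_0+2$, $\theta=Q^{-c}$ and $\epsilon=Q^{-3C_0}$. We work in the subspace fixed by all the $K_\frakp$ in question. Let $E_{\frakp,j}$ be the spectral projection of $\sum_{T\in\calT_\frakp}f_T(T^{z_j})^*f_T(T^{z_j})$ for the interval $[0,\epsilon^2]$. Given a unit vector $v_0$ in the range of $E_{\frakp,0}$, put $v_j=E_{\frakp,j}v_{j-1}$. Since $\sum\|v_j-v_{j-1}\|^2=1-\|v_d\|^2$, Lemma~\ref{lem:twist} gives
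\[\|E_{\frakp,d}\cdots E_{\frakp,0}\|\leq1-Q^{-1/2}.\]
Put $E_j=\prod_\frakp E_{\frakp,j}$. Projections at different primes commute, and there are $\gg Q/\log Q$ primes, so $\|E_d\cdots E_0\|=o(1)$.

On the other hand, $\xi_j=e^{ij\theta(h-h_0)}\xi$ satisfies $\|f_T(T^{z_j})\xi_j\|\leq Q^{-C}$. Hence $\|\xi_j-E_{\frakp,j}\xi_j\|\ll Q^{-2}$, and $\|\xi_j-E_j\xi_j\|=o(1)$. If all the $\xi_j$ were within $1/(4d+4)$ of $\xi$, we would have $\|E_d\cdots E_0\xi\|\geq1/2-o(1)$, a contradiction.
\end{proof}

\subsection{Reductive subgroups}
For a split reductive group and a dominant cocharacter $a$, let $T_a$ be $q^{-\langle\rho,a\rangle}$ times the characteristic function of the double coset of $a(\varpi)$. Its eigenvalue $\widehat T_a(s)$ at the Satake parameter $s$ is the Hall--Littlewood polynomial \cite{Macd}. The coefficients of $\widehat T_a$ are polynomials in $q^{-1}$, and at $q^{-1}=0$ it becomes the Weyl character $\chi_a$. For fixed $q$, the transition matrices between the $\widehat T_a$ and the orbit sums of monomials are unitriangular, with polynomially bounded entries. Put $|s|^a=\max_w|(wa)(s)|$, where $w$ runs over the Weyl group. For a semisimple group, $|s|^a\geq1$.

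\begin{lem}\label{lem:power}
Fix the root datum and $a$. Every sequence of pairs $(q,s)$ with $q\to\infty$ has a subsequence along which $\widehat T_{ma}(s)/|s|^{ma}$ has a limit $e(m)$ for each $m\geq0$. No nonempty finite combination of such limits with positive coefficients vanishes for all $m\geq1$.
\end{lem}
\begin{proof}
We may replace $\widehat T_{ma}$ by $\chi_{ma}$, and assume that $|s|$ is dominant. Pass to a subsequence along which $a(s)/|a(s)|$ converges, and $\alpha(s)^{-1}$ converges for every simple root $\alpha$ of the dual group. The simple roots with nonzero limit define a Levi subgroup. In the limit, only the weights of its representation of highest weight $ma$ survive. By the Weyl character formula, $e(m)=\sum_ip_i(m)\zeta_i^m$ for all $m\geq0$, with polynomials $p_i$ and $\zeta_i\neq0$. A sequence of this form that vanishes for all $m\geq1$ also vanishes at $m=0$, whereas $e(0)=1$.
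\end{proof}

Let $\vartheta=(1,0,\dots,0,-1)$. The lemma implies that for large $q$ and every Satake parameter $s$ of $\SL_n$,
\begin{equation}\label{eq:amp}
|\widehat T_{m\vartheta}(s)|\gg1\quad\text{for some }1\leq m\ll1.
\end{equation}

\begin{lem}\label{lem:count}
Let $Y_0\in M_n(\calO_\frakp)$ generate an \'etale $\calO_\frakp$-algebra and have no eigenvalue of multiplicity greater than $n/2$. Let $H$ be its centralizer in $G_\frakp$. Then $\sum_{g\in H/(H\cap K_\frakp)}T_a(g)$ is $O(1)$ for all $a$, and is $O(q^{-1})$ for $a=m\vartheta$ with $m\geq1$.
\end{lem}
\begin{proof}
The centralizer of $Y_0$ in $\GL_n$ is a product of general linear groups over unramified extensions. Geometrically it is a Levi subgroup with blocks of size at most $n/2$. By its Cartan decomposition, the number of cosets in the support of $T_a$ is $\ll\max_bq^{\Delta(b)}$. Here $b$ runs over the permutations of $a$, and $\Delta(b)$ is the sum of $|b_i-b_j|$ over the pairs $i<j$ in a common block. If $a=m\vartheta$, then $\Delta(b)\leq m(n-2)$, while $\langle\rho,a\rangle=m(n-1)$.

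In general we need $\Delta(b)\leq\frac12\sum_{i<j}|b_i-b_j|$. By decomposing into level sets, we may assume that $b$ consists of $r$ ones and $s=n-r$ zeros, of which $r_i$ and $s_i$ lie in the $i$th block. Then
\[\Delta(b)=\sum_ir_is_i\leq\sum_i\frac{(r_i+s_i)(r_is^2+s_ir^2)}{n^2}\leq\frac{rs}2.\qedhere\]
\end{proof}

\begin{prop}\label{prop:subgroup}
Let $H$ be a proper connected $\Q$-subgroup of $\operatorname{Res}_{F/\Q}G$. A system on $H(\Q)\backslash(S\times G(\A_f))$ has no nonzero Hecke-finite vector.
\end{prop}
\begin{proof}
Let $\Phi$ be a Hecke-finite unit vector. If $H(\Q)$ preserves a proper nonzero subspace of $F^n$, we may assume that $H(\Q)\subset P_k(F)$. Proposition~\ref{prop:spread} then applies with $\sigma=0$ and arbitrarily large $Q$. This is impossible, since $e^{ith}\Phi\to\Phi$ as $t\to0$.

Thus $H(\Q)$ is irreducible on $F^n$, and $H$ is reductive. Choose a maximal $\Q$-torus $\mathbf T_H$ of $H$ and a maximal $\Q$-torus of $\operatorname{Res}_{F/\Q}G$ containing it. Let $p\to\infty$ through rational primes that split these tori. For large $p$, the groups $K_p=\prod_{\frakp\mid p}K_\frakp$ and $K_p\cap H(\Q_p)$ are hyperspecial, and the two tori give their Cartan decompositions. We pass to subsequences freely, and assume that the two root data and the inclusion of cocharacter lattices do not depend on $p$.

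Every element of $G(\A_f)$ lies in $K_p$ at almost all $p$. Hence $\Phi$ differs by $o(1)$ from its restriction $\xi$ to the set lying over $H(\Q_p)K_p$. The representation at $p$ is induced from $H(\Q_p)$, and $\xi$ corresponds to a spherical vector of the inducing representation. Decompose this vector under the Hecke algebra of $H$. The spectral measure of $\xi/\|\xi\|$ is then an average of probability measures $\sigma_t$ on the unitary spherical dual, indexed by Satake parameters $t$ of $H$, with
\begin{equation}\label{eq:moments}
\int\widehat T_a\,d\sigma_t=\sum_bp^{\langle\rho_H,b\rangle-\langle\rho,a\rangle}\,\widehat T^H_b(t).
\end{equation}
Here $b$ runs over the $H$-dominant cocharacters of $\mathbf T_H$ that are Weyl conjugate to $a$. The spectral measure of $\Phi$ is carried by $O(1)$ points $s_i$. We can therefore choose $t$ so that $\sigma=\sigma_t$ gives these points total mass $1-o(1)$.

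There is a dominant $a\neq0$ such that
\begin{equation}\label{eq:vanish}
\int\widehat T_{ma}\,d\sigma\longrightarrow0\quad\text{for every }m\geq1.
\end{equation}
If $H$ has smaller rank than the ambient group, choose $a$ so that the sums \eqref{eq:moments} are empty. If the ranks are equal, then $H$ is geometrically a Levi subgroup, so it centralizes some nonzero $Y_0\in\mathfrak{sl}_n(F)$. By Schur's lemma $F[Y_0]$ is a field. Lemma~\ref{lem:count} then applies, with $a=\vartheta$ in one factor. We shall contradict \eqref{eq:vanish}, and for this we must control the small part of $\sigma$ outside the $s_i$.

Let $a'$ be the sum of $a$ and the dominant conjugate of $-a$. On the unitary dual, $|s|^{a'}=|s|^{2a}$. Let $\mathcal C$ be the convex hull of the Weyl orbit of $a'$. For a real cocharacter $b$ of $\mathbf T_H$, with $H$-dominant conjugate $b_H$ and dominant conjugate $b_G$, put
\[\Theta(b)=p^{\langle\rho_H,b_H\rangle-\langle\rho,b_G\rangle}|t|^{b},\qquad R=\max_{b\in\mathcal C}\Theta(b)\geq1.\]
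The function $\log\Theta$ is linear on the cones of a fixed rational fan. After replacing $a$ by a multiple, we may therefore assume that the maximum is attained at a fixed integral $b$.

We claim that $|s|^{a'}\leq R$ on the support of $\sigma$. Let $\mathcal W$ be the Weyl group. The function $P_N(s)=\sum_{w\in\mathcal W}(wa')(s)^N$ is real on the unitary dual. Fix $p$, expand $P_N^{2r}$ in the Hall--Littlewood basis, and apply \eqref{eq:moments}. This gives
\[\int P_N^{2r}\,d\sigma\ll_p|\mathcal W|^{2r}(rN)^{O(1)}R^{2rN}.\]
Letting $r\to\infty$ shows that $|P_N|\leq|\mathcal W|R^N$ on the support. Letting $N\to\infty$ proves the claim.

Next, some $s_i$ with $\sigma(\{s_i\})\gg1$ satisfies $|s_i|^{a'}\gg R$. This is trivial if $R=1$. Otherwise $b\neq0$. Applying Lemma~\ref{lem:power} for $H$ to the terms of \eqref{eq:moments}, we find a fixed $m\geq1$ with $|\int\widehat T_{mb_G}\,d\sigma|\gg R^m$. Since $|\widehat T_{mb_G}(s)|\ll|s|^{ma'}\leq R^m$ on the support, a set of measure $o(1)$ contributes $o(R^m)$, and the assertion follows.

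For the same reason, only the $s_i$ contribute to the limit of $R^{-m/2}\int\widehat T_{ma}\,d\sigma$. By Lemma~\ref{lem:power}, for $m\geq1$ this limit is a nonempty sum of terms $\lambda_i\kappa_i^me_i(m)$ with $\lambda_i,\kappa_i>0$. As in the proof of that lemma, it is nonzero for some $m\geq1$. This contradicts \eqref{eq:vanish}.
\end{proof}

Call an element of $\frakg_\infty=\mathfrak{sl}_n(F)\otimes_\Q\R$ \emph{generic} if it lies in no proper subspace defined over $\Q$.

\begin{cor}\label{cor:generic}
Let $\Phi$ be a Hecke-finite vector in a system on $G(F)\backslash(\frakg_\infty\times S\times G(\A_f))$. Then the $\frakg_\infty$-coordinate is $\mu_\Phi$-almost everywhere either zero or generic.
\end{cor}
\begin{proof}
Let $W\subset\mathfrak{sl}_n(F)$ be a proper nonzero $\Q$-subspace. It is not an ideal, so the identity component $H$ of its stabilizer is a proper subgroup. Restrict the system to the set on which the smallest rational subspace containing the coordinate is conjugate to $W$. A finite cover of this set maps equivariantly to $H(\Q)\backslash(S\times G(\A_f))$, so the set is null by Proposition~\ref{prop:subgroup}. There are only countably many $W$.
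\end{proof}

\section{Bounds in the cusps}\label{sec:cusp}
The distance to a base point of $X$ is comparable to $\|x\|$ when either is large, and the weak constant terms of a square-integrable form vanish. The following proposition and Lemma~\ref{lem:adm} therefore imply Theorem~\ref{thm:cusp}.

\begin{prop}\label{prop:cusp}
There are a compact set $\Omega_0\subset X$ and constants $C,\eta>0$ such that, for every admissible $\phi$ of order $D$, every $k$, and every $x$ with coordinates at least $-c_0$,
\[\|\phi\|_x\ll\|x\|^C\|\phi\|_{L^2(\Omega_0)},\qquad\|(1-w_k)\phi\|_x\ll\|x\|^Ce^{-\eta x_k}\|\phi\|_{L^2(\Omega_0)}.\]
\end{prop}
\begin{proof}
We use induction on the rank, the case of the trivial group being clear. Let $\phi\neq0$ and put $\psi_k=(1-w_k)\phi$.

\emph{Step 1: the constant terms.} For an integer $m$, the function $L_k(m)w_k\phi$ is a combination of the $L_k(i)w_k\phi$, $0\leq i<D$, with coefficients $O((1+|m|)^D)$. This is because the eigenvalues of $L_k(1)$ on $w_k\phi$ have modulus one. A translation with $m\ll\|x\|$ moves the box at $x$ to a region where $h_k$ is bounded. There we apply Lemma~\ref{lem:levi} and the induction hypothesis for $M_k'$, and integrate over $y$. We obtain a compact set $\Omega_1$ and $\eta_0>0$ such that, with the normalization $\|\phi\|_{L^2(\Omega_1)}=1$,
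\begin{equation}\label{eq:ind}
\|w_k\phi\|_x\ll\|x\|^C,\qquad\|(1-w_i)w_k\phi\|_x\ll\|x\|^Ce^{-\eta_0x_i}.
\end{equation}
Since $\psi_i=(1-w_i)\psi_k+(1-w_i)w_k\phi$, it follows from \eqref{eq:local} that for all $i$ and $k$,
\begin{equation}\label{eq:compare}
\|\psi_i\|_x\ll\sum_{0\leq m<D}\|\psi_k\|_{x+me_i}+\|x\|^Ce^{-\eta_0x_i}.
\end{equation}

\emph{Step 2: the Laplace transform.} Let $\delta=n^{-2}$, where $n$ is the size of the largest factor, and define
\begin{gather*}
\mathcal R_k=\{g\in P_k(F)\backslash G(\A):\ell_k\geq(1-\delta)\ell,\ \ell\geq1\},\\
M(\eta)=1+\sum_k\int_{\mathcal R_k}|\psi_k|^2e^{\eta\ell_k}.
\end{gather*}
By reduction theory for $M_k$, every point of $P_k(F)\backslash G(\A)$ has a representative with $x_i\geq-c_0$ for $i\neq k$. On $\mathcal R_k$, \eqref{eq:concave} gives $x_k\geq\frac32\ell$, so this representative lies in $\frakS$.

There is $\eta_1>0$, independent of $\phi$, such that $M$ is finite on a neighborhood of $[0,\eta_1]$. Indeed, condition (b) and \cite[I.4.1]{MW} bound $\|\phi\|_x$ by a polynomial in $\|x\|$ that may depend on $\phi$. Thus $\|(c_k-w_k)\phi\|_x$ is at most such a polynomial times $e^{-x_k/2}$. Also, $(1-c_k)\phi$ decays rapidly on $\mathcal R_k$ by \cite[I.2]{MW}. We take $\eta_1\leq\eta_0$, and smaller than the constant $c$ of Proposition~\ref{prop:spread}.

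Let $\|x\|$ be large, and choose $k$ so that $\ell_k$ is maximal at $x$. Then all boxes within distance $D$ of $x$ map into $\mathcal R_k$, and $\ell=\ell_k+O(1)$ on them. Summing \eqref{eq:compare} over boxes, after enlarging $\Omega_1$ if necessary, gives
\begin{equation}\label{eq:boundary}
\int_{\frakS\cap\{x_i\geq\ell\}}|\psi_i|^2e^{\eta\ell}\ll M(\eta)\qquad(0\leq\eta\leq\eta_1).
\end{equation}

\emph{Step 3: a differential inequality.} Put $\calL=\log M$ and $y(\eta)=\calL(\eta)-\calL((1-\delta)\eta)$. The function $M$ is the Laplace transform of a measure on $[0,\infty)$. Thus $\calL'$ and $\calL''$ are the mean and the variance of the corresponding tilted probability measure. We claim that
\begin{equation}\label{eq:ode}
\calL''(\eta)\geq e^{cy(\eta)}\quad\text{whenever }0\leq\eta\leq\eta_1\text{ and }y(\eta)\geq C.
\end{equation}

Let $y=y(\eta)$ be large, and put $Q=e^{c_1y}$ with $c_1$ small. Since $M(\eta)\geq e^y$, one of the integrals defining $M(\eta)$, say the $k$th, is $\gg M(\eta)$. With $C_1$ large, let
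\[\mathcal R'=\mathcal R_k\cap\{\ell\geq C_1\log Q\},\qquad\xi=1_{\mathcal R'}e^{\eta\ell_k/2}\psi_k,\qquad\sigma=\frac{\eta}{2k(n-k)}.\]
We regard $\xi$ as a vector in the system $L^2(P_k(F)\backslash G(\A))$ for the simple factor containing $k$.

For good $\frakp$ with $Q\leq q\leq2Q$ and $T\in\calT_\frakp$, let $f_T$ be the minimal polynomial of $T$ on $\phi$. Its roots have size at most $q^{O(1)}$, because this bounds the norm of $T$ on $L^2(X,e^{-\ell}dV)$. We have $f_T(T)\psi_k=0$. Hence $\|f_T(T^\sigma)\xi\|$ is at most $Q^{O(1)}$ times the norm of $e^{\eta\ell_k/2}\psi_k$ on a boundary layer $\partial$. This layer consists of the points that can be moved both into $\mathcal R'$ and into its complement by elements of $G_\frakp$ of norm $Q^{O(1)}$.

Such a move changes $\ell$ and $\ell_k$ by $O(\log Q)$. If $C_1$ is large, \eqref{eq:concave} shows that the points of $\partial$ and of $\mathcal R_k\setminus\mathcal R'$ have representatives in $\frakS$ with $x_k\geq\ell$. On both sets we also have $\ell_k\leq(1-\delta)\ell+O(\log Q)$. By \eqref{eq:boundary}, the integral of $|\psi_k|^2e^{\eta\ell_k}$ over them is
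\[\ll Q^{O(1)}M((1-\delta)\eta)=Q^{O(1)}e^{-y}M(\eta).\]
If $c_1$ is small, then $\|\xi\|^2\gg M(\eta)$, and Proposition~\ref{prop:spread} applies to $\xi/\|\xi\|$. Therefore
\[\calL''(\eta)\geq M(\eta)^{-1}\|(\ell_k-\calL'(\eta))\xi\|^2\gg Q^{c},\]
which proves \eqref{eq:ode}.

\emph{Step 4: conclusion.} Since $\calL'$ is nonnegative and increasing, $y'\geq\delta\calL'$. Put $\eta_2=\eta_1/2$ and $\tilde y(\eta)=y(\eta_2)+\delta(\calL(\eta)-\calL(\eta_2))$, so that $\tilde y\leq y$ on $[\eta_2,\eta_1]$. If $y(\eta_2)\geq C$, then $\tilde y'\geq0$ and $\tilde y''\geq\delta e^{c\tilde y}$ on this interval. Such a function becomes infinite within time $O(e^{-cy(\eta_2)/2})$. Since $M(\eta_1)$ is finite, we conclude that $y(\eta_2)\ll1$.

By convexity, $\calL'(\eta_3)\ll1$ for $\eta_3=(1-\delta)\eta_2$. By Markov's inequality, half of $M(\eta_3)$ comes from the term $1$ and the regions where $\ell_k\ll1$. Thus $M(\eta_3)\ll\|\phi\|^2_{L^2(\Omega_0)}$ for a fixed compact set $\Omega_0\supset\Omega_1$. It follows that $\|\psi_k\|_x\ll e^{-c\|x\|}\|\phi\|_{L^2(\Omega_0)}$ whenever $\ell_k$ is within $O(1)$ of being maximal at $x$. The two assertions now follow from $\phi=\psi_k+w_k\phi$, \eqref{eq:ind} and \eqref{eq:compare}.
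\end{proof}

\section{Quantum unique ergodicity of Eisenstein series}\label{sec:que}
We return to $G=\SL_n$. Let $(\phi_j)$ be as in Theorem~\ref{thm:que}, with Laplace eigenvalues $\hbar_j^{-2}$, normalized by $\|\phi_j\|_{L^2(\Omega_0)}=1$. By Proposition~\ref{prop:cusp} the sequence is bounded in $L^2_{\mathrm{loc}}$. We pass to subsequences freely.

We use the standard properties of semiclassical measures \cite[Chapter~5]{Zwo}. Two locally bounded sequences $\psi_j,\psi_j'$ of eigenfunctions on $S$ with eigenvalues $\hbar_j^{-2}$ have a joint limit measure on the unit cosphere bundle $S^*S$. It projects to the limit of $\psi_j\overline{\psi_j'}\,dV$. This measure is sesquilinear and positive semidefinite in the two sequences, and is compatible with isometries. For functions on $G(\A)/K_\infty$, we obtain measures on $S^*S\times G(\A_f)$.

When the measure of a sequence is finite on the relevant quotient, we obtain a system in the sense of Section~\ref{sec:hecke}. It is the completion of the space of formal sums $\sum_gf_g\cdot g\Phi$, with $g\in G(\A_f)$ and $f_g$ bounded Borel functions, in which inner products are computed from the joint measures of the right translates. Linear relations among Hecke translates pass to the limit after their coefficients are normalized. Thus every uniform bound for the dimension of a Hecke module holds for $\Phi$ as well.

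A covector has the form $g\cdot H$, with $g\in G_\infty$ and $H\in\frakg_\infty$ Hermitian, and we call $Y=\Ad(g)H$ its \emph{momentum}. It is semisimple and nonzero. The measure of a sequence of $N_I(\A)$-invariant functions is $N_I(\A)$-invariant, and is carried by the set where $Y\in\Lie P_I(F_\infty)$.

\subsection{Contribution of the constant terms}
Let $\mu$ be the measure of $(\phi_j)$.

\begin{prop}\label{prop:constant}
For every $k$, we have $w_k\phi_j\to0$ in $L^2_{\mathrm{loc}}$. The measure $\mu$ is finite and nonzero, and $\mu(\ell>R)\ll e^{-cR}$.
\end{prop}
\begin{proof}
The normalization gives $\mu\neq0$. Choose a largest set $I$ for which the measure $\nu$ of $(w_I\phi_j)$ is nonzero. Then $\nu$ is also the measure of $\prod_{i\notin I}(1-w_i)w_I\phi_j$. By \eqref{eq:local} and Proposition~\ref{prop:cusp} for $M_I'$, it decays exponentially in the cusps of $M_I'$ as long as the central coordinates remain in a compact set. It therefore suffices to show that $I$ is empty.

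Suppose that it is not. On each such slice $\nu$ is finite, and Lemma~\ref{lem:levi} allows us to apply Corollary~\ref{cor:generic} to each simple factor of $M_I'$. Thus, $\nu$-almost everywhere, each diagonal block of $Y$ is either a scalar in $F_\infty$ or preserves no proper nonzero $F$-subspace. The blocks cannot all be the same scalar. Hence there is $k\in I$ such that the following set $Z_0$ has positive measure: the two blocks adjacent to $k$ satisfy the above alternative, and are not the same scalar.

Put $J=I\setminus\{k\}$ and $\psi_j=w_J\phi_j$. Let $G'=\SL(V')$ be the factor of $M_J'$ that merges the two blocks, let $\Lambda\subset V'$ be the subspace preserved by $P_k$, and let $N=N_k\cap G'$. Let $\mu'$ and $\nu'$ be the measures of $(\psi_j)$ and $(c_k\psi_j)$, regarded on the quotient by $P_I(F)$. The set $Z_0$ is invariant under $N_I(\A)$ and under the center of $M_I(F_\infty)$. By \eqref{eq:weak}, $\nu'(Z_0)>0$.

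Let $Z\subset Z_0$ be the set on which $\Lambda$ is the only $Y$-invariant $F$-subspace of $V'$ of its dimension. We claim that $\nu'(Z_0\setminus Z)=0$. Fix another subspace $\Lambda'$ of the same dimension. The condition that $Y$ preserve $\Lambda'$ is algebraic, so on an $N(F_\infty)$-orbit it holds either on a null set or everywhere. In the second case $Y$ preserves $u\Lambda'$ for all $u\in N(F_\infty)$. It then preserves their intersection $\Lambda\cap\Lambda'$ and their sum $\Lambda+\Lambda'$. In the quotient of these two spaces it preserves every complement of the image of $\Lambda$, so it acts there as a scalar. The alternative defining $Z_0$ now forces both blocks to equal this scalar, which is excluded. The claim follows from the invariance of $\nu'$. By definition, $Z$ injects into the quotient by $P_J(F)$.

Let $a(t)\in G'(F_\infty)$ be the analogue of $a_k(t)$ for the group $G'$. The normalized translates of $c_k\psi_j$ under $a(t)$ span a space of dimension at most $D'=O(1)$, and their eigenvalues have modulus at most one when $t\geq0$. By the Cayley--Hamilton theorem, for every $m\geq1$ the function $c_k\psi_j$ is a combination, with bounded coefficients, of its normalized translates by $a(-m),\dots,a(-D'm)$. Choose a relatively compact $N_I(\A)$-invariant set $\Sigma_0\subset Z_0$ with $\nu'(\Sigma_0)>0$. Then $\nu'(\Sigma_0)\ll\sum_{1\leq i\leq D'}\nu'(a(-im)\Sigma_0)$ for every $m$. Consequently
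\begin{equation}\label{eq:diverge}
\nu'(\Sigma_T)\to\infty\quad(T\to\infty),\qquad\text{where }\Sigma_T=\bigcup_{0\leq m\leq T}a(-m)\Sigma_0.
\end{equation}

Let $\ell'$ be the function $\ell$ for $G'$, and let $B_R=\{R\leq|\ell'|<R+1\}$. We have
\begin{equation}\label{eq:nondiv}
\nu'(\Sigma_T\cap B_R)\ll e^{-cR}\nu'(\Sigma_T),
\end{equation}
with a constant that may depend on $\Sigma_0$. To see this, average over $u\in N(F)\backslash N(\A)$. If $\ell'(ua(-m)g)\geq R$ with $g$ in a compact set, Minkowski's theorem gives a nonzero row vector $(v_1,v_2)$ whose image in the corresponding lattice has length $O(\epsilon)$, where $\epsilon=e^{-cR}$. Write $a(-m)=\diag(\alpha^{-1}1_r,\beta1_s)$, with $\alpha^r=\beta^s\geq1$, and put $d_F=[F:\Q]$. For large $R$ we must have $v_1\neq0$. There are $O((\epsilon\alpha)^{rd_F})$ possible $v_1$, and for each of them the average number of possible $v_2$ is $O((\epsilon/\beta)^{sd_F})$. This proves \eqref{eq:nondiv}.

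Since $Z$ injects into the quotient by $P_J(F)$, Proposition~\ref{prop:cusp} for $M_J'$ gives $\mu'(\Sigma_T\cap Z\cap B_R)\ll(1+R)^C$, uniformly in $T$. The joint measure of $(\psi_j)$ and $(c_k\psi_j)$ has average $\nu'$ over $N(F)\backslash N(\A)$, so it agrees with $\nu'$ on $\Sigma_T$. By the Cauchy--Schwarz inequality,
\[\nu'(\Sigma_T)\leq\sum_{R\geq0}\mu'(\Sigma_T\cap Z\cap B_R)^{1/2}\,\nu'(\Sigma_T\cap B_R)^{1/2}\ll\nu'(\Sigma_T)^{1/2}.\]
This contradicts \eqref{eq:diverge}.
\end{proof}

\subsection{Contribution of thin tubes}
Let $p$ be a real homogeneous $G_\infty$-invariant polynomial of degree $m$ on $T^*S$. It is the semiclassical symbol of $\hbar^m\mathcal D$ for a formally self-adjoint invariant operator $\mathcal D$. The eigenvalues of $\hbar_j^m\mathcal D$ on $\phi_j$ are real, and they are bounded by elliptic regularity. Hence $p$ is constant on the support of $\mu$, and $\mu$ is invariant under the Hamiltonian flow $g\cdot H\mapsto g\exp(t\nabla p(H))\cdot H$.

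It follows that $\mu$ and all its translates are carried by a single orbit $G_\infty\cdot H_0$, where $H_0\neq0$ is diagonal with nonincreasing entries. We lift all the joint measures to $G_\infty$ using the Haar measure of the compact stabilizer of $H_0$. From now on $\mu$ is a finite measure on $\widetilde X=\Gamma\backslash G_\infty$. It equals $\mu_\Phi$ for a $K_f$-fixed vector $\Phi$ in a system $\calV$ on $G(F)\backslash G(\A)$. Since $\phi_j$ is a sum of at most $D$ Hecke eigenfunctions, $\Phi$ is an orthogonal sum of at most $D$ joint eigenvectors of the good Hecke algebras.

Choose a place $v_0$ and an index $k$ at which two consecutive entries of $H_0$ differ. Let $\omega\in\frakg_\infty$ be $\diag(\frac{n-k}n1_k,-\frac kn1_{n-k})$ at $v_0$ and zero at the other places. It is a traceless polynomial in the $v_0$-component of $H_0$, and hence a combination of gradients $\nabla p(H_0)$. Thus $\mu$ is invariant under right translation by $a_t=\exp(t\omega)$. Put
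\[B_\delta=\{b\in G_\infty:\|b-1\|\leq1,\ \|b\omega-\omega b\|\leq\delta\}.\]

\begin{lem}\label{lem:tube}
There are $\kappa,c_1,c_2>0$ with the following property. Let $\Omega\subset G_\infty$ be compact, let $\delta$ be small in terms of $\Omega$, and put $t_0=c_1\log(1/\delta)$. If $g\in\Omega$ satisfies $\ell(ga_{\pm t_0})\leq c_2t_0$, then every $K_f$-fixed joint Hecke eigenvector $\Psi\in\calV$ satisfies
\[\mu_\Psi(\Gamma gB_\delta)\ll\delta^\kappa\|\Psi\|^2.\]
\end{lem}
\begin{proof}
Put $Y=\Ad(g)\omega$ and $Q=e^{t_0/C_1}$. We choose $C_1$ large and then $c_1$ small. Call $\gamma\in G(F)$ a \emph{return} if its denominator is at most $Q^{C}$ and $\gamma gB_\delta$ meets $gB_\delta$. Here $C$ is a constant large enough for the Hecke operators used below. A return is bounded in $G_\infty$, and $\|[\gamma,Y]\|\ll_\Omega\delta$. Let $\frakW\subset M_n(F)$ be the algebra of matrices commuting with all returns. It is defined by $O(1)$ linear equations of height $Q^{O(1)}$. Hence it has a basis of height $Q^{O(1)}$, and there is $Y'\in\frakW\otimes_\Q\R$ with $\|Y-Y'\|\leq\delta^{1/2}$.

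We claim that some element of $\frakW$ has no eigenvalue of multiplicity greater than $n/2$. Otherwise, a simple module occurs in $\overline F{}^n$ with multiplicity greater than $n/2$. It is one-dimensional and unique, so it is a character $\chi:\frakW\to F$. Let $\mathfrak r$ be the radical of $\frakW$, acting on row vectors. For a suitable $i$, the invariant subspaces $\Lambda_2=F^n\mathfrak r^i$ and $\Lambda_1=\Lambda_2\ker\chi$ are distinct. They have height $Q^{O(1)}$, and $\frakW$ acts on their quotient by $\chi$.

At each place, $\chi(Y')$ is close to an eigenvalue of $Y$. These eigenvalues vanish away from $v_0$ and have modulus at least $1/n$ at $v_0$. The real trace of $Y'$ on one of the spaces $\Lambda_i\otimes\R$ therefore has modulus at least $1/(4n)$. For $|t|\leq t_0$, the matrix $\exp(-tY')\exp(tY)$ and its inverse are bounded. Thus, for one choice of sign, the lattice $(\Lambda_i\cap\calO_F^n)ga_{\pm t_0}$ has covolume at most $Q^{O(1)}e^{-t_0/(4n)}\leq e^{-t_0/(8n)}$. If $c_2$ is small, this contradicts the hypothesis on $g$, and the claim is proved.

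The condition in the claim is the nonvanishing of a polynomial of bounded degree. Taking the semisimple part of a small integral combination of the basis, we find a semisimple integral matrix $Y_0\in\frakW$ of height $Q^{O(1)}$ that satisfies it. Lemma~\ref{lem:count} applies to $Y_0$ at all but $O(1)$ primes with $Q\leq q\leq2Q$. Let $N\asymp Q/\log Q$ be the number of these primes. By \eqref{eq:amp}, at each of them we can choose $1\leq m_\frakp\ll1$ such that the eigenvalue $\lambda_\frakp$ of $T_{m_\frakp\vartheta}$ on $\Psi$ has $|\lambda_\frakp|\gg1$. The self-adjoint operator $\mathcal K=\sum_\frakp\lambda_\frakp^{-1}T_{m_\frakp\vartheta}$ satisfies $\mathcal K\Psi=N\Psi$.

Let $\beta$ be the characteristic function of $\Gamma gB_\delta$. By Schur's test, $\|\beta\mathcal K^2\beta\|$ is at most the sum of $|\mathcal K^2|$ over the $K_f$-cosets that contain a return. Returns commute with $Y_0$, and $T_{m_\frakp\vartheta}^2$ is a combination of $O(1)$ operators $T_a$ with bounded coefficients. Lemma~\ref{lem:count} gives $\|\beta\mathcal K^2\beta\|\ll N+N^2Q^{-2}\ll N$. Therefore
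\[N\|\beta\Psi\|^2=\langle\Psi,\mathcal K\beta\Psi\rangle\ll N^{1/2}\|\Psi\|\,\|\beta\Psi\|,\]
and the lemma follows.
\end{proof}

\subsection{Unipotent invariance}
The group $U=N_k(F_{v_0})$ is a real vector space, which $u\mapsto a_{-t}ua_t$ contracts by the factor $e^{-t}$. For $x\in\widetilde X$, let $\zeta(x)$ be the leafwise measure of $\mu$ along $U$. It is a Radon measure on $U$, defined up to a scalar. We use the following standard facts \cite[Sections~6--7]{Pisa}.

On a conull set, $\zeta(xu)$ is the translate of $\zeta(x)$ by $u^{-1}$, and $\zeta(xa_1)$ is its dilate by $e^{-1}$. An $a_1$-invariant function is essentially constant on $U$-leaves. Hence conditioning on such a function does not change the leafwise measures, and two finite $a_1$-invariant measures have the same leafwise measures wherever they are mutually absolutely continuous. Let $I_x\subset U$ be the group of translations that preserve $\zeta(x)$ up to a scalar. By Poincar\'e recurrence, applied to the dilation, $I_x$ is almost surely a linear subspace, the scalar is one, and $I_{xa_1}=I_x$.

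\begin{prop}\label{prop:unipotent}
We have $I_x\neq0$ for $\mu$-almost every $x$.
\end{prop}
\begin{proof}
For $\gamma\in G(F)$, the lifts of $\mu$ and $\gamma\mu$ to $G_\infty$ come from finite $a_1$-invariant measures on a common finite cover of $\widetilde X$. So there is a conull set in $G_\infty$ on which $\zeta(\gamma g)=\zeta(g)$ whenever both points belong to it. We may therefore extend $\zeta$ to a $G(F)$-invariant Borel function on $G_\infty$, and hence to a $G(\A_f)$-invariant function on $G(F)\backslash G(\A)$.

Let $\calZ$ be the $\sigma$-algebra generated by $\zeta$, which is invariant under $a_1$. For $E\in\calZ$, multiplication by $1_E$ commutes with the Hecke operators. Thus $1_E\Phi$ is again an orthogonal sum of at most $D$ eigenvectors. For $g$ as in Lemma~\ref{lem:tube}, we get $\mu(\Gamma gB_\delta\cap E)\ll\delta^\kappa\mu(E)$. In terms of conditional measures, this says that
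\begin{equation}\label{eq:conditional}
\mu(\Gamma gB_\delta\mid\calZ)\ll\delta^\kappa\quad\text{almost everywhere.}
\end{equation}

Suppose that the invariant set $\{I_x=0\}\in\calZ$ has positive measure, and replace $\mu$ by its normalized restriction to this set. Since $\mu$ has exponential tails, there is a countable partition $\calP$ of finite entropy whose atoms are small compared with the injectivity radius. Let $\calP_m$ record the atom containing $xa_m$, and put $\calP_{\geq m}=\bigvee_{i\geq m}\calP_i$. We estimate the relative entropy
\[\mathsf h=\mathsf H(\calP_{-1}\mid\calP_{\geq0}\vee\calZ)=\lim_{N\to\infty}\frac1{2N}\mathsf H(\calP_{-N}\vee\dots\vee\calP_N\mid\calZ)\]
in two ways.

The atom of $\calP_{-N}\vee\dots\vee\calP_N$ containing $\Gamma g$ lies in $\Gamma gB_\delta$, with $\delta\asymp e^{-N}$. If $\Omega$ and $N$ are large, the invariance of $\mu$ shows that the points $\Gamma g$ allowed in Lemma~\ref{lem:tube} have measure at least $1/2$. By \eqref{eq:conditional}, $\mathsf h\geq\kappa/4$.

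On the other hand, two points in the same atom of $\calP_{\geq0}$ have the form $x$ and $xzu$, where $z$ centralizes $\omega$, $u\in U$, and both are small. By Lusin's theorem, choose a compact set $E$ of measure at least $1-\epsilon$, contained in all the conull sets above, on which $\zeta$ and the label of the $\calP_{-1}$-atom are continuous. If $x,xu\in E$ have the same $\zeta$, then $u\in I_x$, so $u=1$. By compactness, there is $\epsilon'>0$ such that $x,xzu\in E$ lie in the same atom of $\calP_{-1}$ whenever they have the same $\zeta$, $u$ is small, and $\|z-1\|\leq\epsilon'$.

Let $\calQ$ be a refinement of $\calP$ of finite entropy whose atoms are much smaller than $\epsilon'$. The flow does not change $z$. So for every $m\geq0$, the $\sigma$-algebra $\calP_{\geq0}\vee\calQ_m\vee\calZ$ determines $\calP_{-1}$ on $E$. The conditional entropy of $\calP_{-1}$ with respect to it is thus at most some $r(\epsilon)$, independent of $m$, with $r(\epsilon)\to0$ as $\epsilon\to0$. The chain rule and invariance give
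\[N\mathsf h=\mathsf H(\calP_{-N}\vee\dots\vee\calP_{-1}\mid\calP_{\geq0}\vee\calZ)\leq\mathsf H(\calQ)+Nr(\epsilon).\]
Hence $\mathsf h=0$, which is a contradiction.
\end{proof}

It remains to combine these results.

\begin{proof}[Proof of Theorem~\ref{thm:que}]
Choose a line $\mathfrak u_x\subset\Lie I_x$ as a measurable function of $I_x$. For $x=\Gamma g$, let $W(g)$ be the smallest $\Q$-subspace of $\mathfrak{sl}_n(F)$ whose real span contains $\Ad(g)\mathfrak u_x$. Then $W(ga_1)=W(g)$. Let $\mathbf w(g)$ be a primitive integral generator of the top exterior power of $W(g)$. The function $\Gamma g\mapsto\|\Ad(g)^{-1}\mathbf w(g)\|$ is well defined and positive. Poincar\'e recurrence in both time directions shows that $\Ad(g)^{-1}\mathbf w(g)$ is almost surely fixed by $a_1$. Thus $\Ad(g)\omega$ normalizes $W(g)\otimes\R$.

By Corollary~\ref{cor:generic}, $\Ad(g)\omega$ is almost surely generic. The normalizer of $W(g)$ is a rational subspace, so it is the whole Lie algebra. Hence $W(g)$ is a nonzero ideal, and $W(g)=\mathfrak{sl}_n(F)$.

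By Ratner's theorem \cite{Rat}, a one-parameter unipotent orbit through $\Gamma g$ is equidistributed in a closed orbit $\Gamma H(\R)^\circ g$ of finite volume. Here $H$ can be taken to be a $\Q$-subgroup \cite{Shah}. For the orbit of $\exp\mathfrak u_x$, the Lie algebra of $H$ contains $W(g)$. So for $\mu$-almost every $x$, this orbit is equidistributed for the Haar measure of $\widetilde X$. Now disintegrate $\mu$ according to the value of $I_x$. Each conditional measure is invariant under that value, because its leafwise measures are. By Birkhoff's theorem, almost every conditional measure is the Haar probability measure. Therefore $\mu$ is a positive multiple of the Haar measure.

We have shown that every subsequence of $(\phi_j)$ has a further subsequence along which the normalized measures $|\phi_j|^2dV$ converge on compact sets to $c\,dV$ for some $c>0$. Since the boundaries of $A$ and $B$ have volume zero, the ratio $\mu_{\phi_j}(A)/\mu_{\phi_j}(B)$ tends to $\Vol(A)/\Vol(B)$ along that subsequence. The limit does not depend on the subsequence, so it is the limit of the whole sequence.
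\end{proof}

\end{document}
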